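\documentclass{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Rmk}[Def]{Remark}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HR}{\mathscr{H}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\NN}{\mathscr{N}}
\renewcommand{\SS}{\mathscr{S}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\df}{\,\mathrm{d}}
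\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\newcommand{\cat}{\textup{\textsf{GlobHyp}}_2}

\title{Hadamard states for self-interacting bosonic fields\\ on two-dimensional globally hyperbolic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear fields admit Hadamard states on every globally hyperbolic spacetime \cite{FNW,Lew,FS}. For a self-interacting scalar field on a general background, the locally covariant theory and its Hadamard states have been known as formal power series. We construct both non-perturbatively for the $P(\phi)_2$ model, at arbitrary coupling strength and on every two-dimensional globally hyperbolic spacetime. We first solve the Schr\"odinger equation along arbitrary spacelike foliations of a cylinder and prove that the result does not depend on the foliation. This yields a functor in the sense of \cite{BFV} which satisfies Einstein causality and the time-slice axiom. We then show that the smooth solutions of the Schr\"odinger equation form a dense invariant domain for the fields, on which the nonlinear field equation holds and on which all $m$-point functions satisfy the ordered microlocal spectrum condition.
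\end{abstract}

\section{Introduction}

\subsection{Interacting fields on curved spacetimes}

A general spacetime has no symmetries which could single out a vacuum or a representation of the field. The algebraic approach therefore divides the construction of a quantum field theory into two tasks. One assigns algebras of observables to all spacetimes in a local and covariant way, and one shows that these algebras have physically acceptable states. For the first task we use the framework of Brunetti, Fredenhagen and Verch \cite{BFV}.

\begin{Def}
The objects of the category $\cat$ are the smooth, connected, oriented and time-oriented, globally hyperbolic spacetimes $(M,g)$ of dimension two. Its morphisms are the isometric embeddings which preserve both orientations and have causally convex image.

A locally covariant quantum field theory is a functor $\A$ from $\cat$ to unital $C^*$-algebras with injective unital $*$-homomorphisms. It is causal if morphisms with causally disjoint images give commuting subalgebras. It satisfies the time-slice axiom if $\A(j)$ is an isomorphism whenever the image of $j$ contains a Cauchy surface.
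\end{Def}

Linear field equations give such functors in every dimension. Interactions have been included over the ring of formal power series \cite{BF,HW}. Buchholz and Fredenhagen \cite{BuF} associate $C^*$-algebras with interacting Lagrangians by generators and relations, which moves the difficulty to the existence of suitable states.

The standard non-perturbative model is $P(\phi)_2$, with field equation
\begin{align}\label{FieldEq}
 \Box_g\phi=P'(\phi)
\end{align}
in signature $(-,+)$. Throughout, $P$ is a real polynomial of degree $2n\geq4$ with positive leading coefficient. On Minkowski space the model goes back to Glimm and Jaffe \cite{GJ}. Its Lorentz covariance is already a substantial theorem \cite{CJ,Ro2}, since the construction uses a fixed time axis. The model has also been constructed on de Sitter space \cite{FHN,BJM} and studied for static metrics \cite{GP}. The work closest to ours is that of Dimock \cite{Dim}, who treated coefficients depending on space and time, to which a conformal factor in the metric can be reduced. Local $S$-matrices have been studied for $P(\phi)_2$ in \cite{Sch} and for the sine-Gordon model in \cite{BFR}, in both cases on Minkowski space.

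\subsection{States and the microlocal spectrum condition}

For linear fields the acceptable states are the Hadamard states, which Radzikowski \cite{Rad} characterized by the wave front set of the two-point function. Their existence was proved by deformation of the spacetime in \cite{FNW}. Lewandowski \cite{Lew} gave a construction from Hadamard series for wave operators on vector bundles, and the positivity properties needed in that setting were established in \cite{IS,FS}. Linearized gravity has since been treated on certain backgrounds \cite{Ger,GMW}. All these arguments use that the two-point function solves a linear wave equation.

Brunetti, Fredenhagen and K\"ohler \cite{BFK} proposed a microlocal spectrum condition on all $m$-point functions as the replacement of the Hadamard condition for interacting fields. We use it in the following ordered form, whose analytic version is the basic assumption of \cite{SW}. Let $V^+\subset T^*M$ be the closed cone of covectors which are non-negative on future-directed timelike vectors. The wave front set of a Hilbert space valued distribution $u$ is defined by the decay of $\|u(\theta e^{-i\xi\cdot p})\|$ for cut-offs $\theta$, see \cite{SVW}.

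\begin{Def}\label{DefHad}
Consider a collection of fields with a common invariant domain. A vector $\Psi$ in this domain is called Hadamard if, for all $m$ and all fields $\Phi_1,\dots,\Phi_m$ of the collection, the last non-zero covector of every point
$$(p_1,\xi_1;\dots;p_m,\xi_m)\in\WF\big(\Phi_1(\cdot)\cdots\Phi_m(\cdot)\Psi\big)$$
belongs to $V^+$.
\end{Def}

For quasifree states of the Klein--Gordon field, the case $m=1$ is equivalent to Radzikowski's condition \cite{SVW}.

\subsection{This work}

We carry out both tasks for the $P(\phi)_2$ model. The result is Theorem \ref{Main}. It provides a causal, locally covariant theory with the time-slice property. On every $M\in\cat$ it provides a faithful representation with a dense domain of Hadamard vectors, on which (\ref{FieldEq}) holds with covariant Wick powers. The coupling need not be small, the Cauchy surfaces need not be compact, and there is no assumption of symmetry, analyticity or bounded geometry. To our knowledge, neither the functor nor the existence of Hadamard states on general backgrounds was known for this model outside perturbation theory.

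The main point is the choice of the domain. For a time-dependent interaction there is no reason for the domains of high powers of the Hamiltonian to be preserved by the evolution. We use instead the vectors whose Schr\"odinger orbit is smooth in time. Section 2 shows that these are dense and lie in the domain of every power of the number operator. This is a time-dependent counterpart of Rosen's higher order estimates \cite{Ro1}.

In Section 3 this regularity allows us to integrate the Tomonaga--Schwinger equation, which is known for the free field on a cylinder \cite{Kuc,TV}. The commutator of the free generators with the interaction has an anomalous term, and this term is cancelled by Hadamard normal ordering. The functor is then built from Bogoliubov's local $S$-matrices, following the scheme of \cite{BF}. In Section 4 we pass to arbitrary spacetimes by a version of the deformation idea of \cite{FNW}, and we derive the Hadamard property from the semiboundedness of the Hamiltonians by a positive commutator argument. The estimates behind Section 2 are proved in the Appendix.

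\section{Preliminaries}

Scalar products are antilinear in the first argument. A prime on a function of $x$ denotes $\partial_x$. The positive constants $c,C$ may change from line to line. For a compact subset $K$ of a spacetime we put $K^\diamond:=J^+(K)\cap J^-(K)$, which is compact by global hyperbolicity.

\subsection{Charts}

Let $S^1=\R/2\pi\Z$, and let $Z=\R\times S^1$ be the cylinder with metric $g_0=-\mathrm dt^2+\mathrm dx^2=\mathrm du^+\mathrm du^-$, where $u^\pm=x\pm t$. Let $\mathcal G$ be the convex set of smooth $f\colon\R\to\R$ with $f'>0$ and $f(x+2\pi)=f(x)+2\pi$. A pair $f=(f^+,f^-)\in\mathcal G^2$ acts conformally on $Z$ by $u^\pm\mapsto f^\pm(u^\pm)$.

A \emph{chart} of $M\in\cat$ is a conformal embedding $M\to Z$ which preserves both orientations and has causally convex image. In a chart we regard $M$ as a subset of $Z$ and write $g=\rho g_0$. The existence of charts is known, see \cite{BGS}.

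\begin{Lem}\label{Charts}
\begin{itemize}
\item[(i)] For every smooth spacelike Cauchy surface $\Sigma\subset M$ there is a chart in which $\Sigma\subset\{t=0\}$ and $J_Z^\pm(M)\cap\{t=0\}\subset\Sigma$.
\item[(ii)] If $\iota_1,\iota_2$ are charts and $K\subset M$ is compact, then $\iota_2=f\circ\iota_1$ near $K$ for some $f\in\mathcal G^2$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Pass to the universal cover of $M$. On the lift of $\Sigma$ choose an oriented coordinate. It shall have range $(-1,1)$ if $\Sigma$ is not compact, and range $\R$ with deck transformation $x\mapsto x+2\pi$ otherwise. The two null curves through a point $p$ meet the lift of $\Sigma$ exactly once and transversally, at coordinates $u^+(p)$ and $u^-(p)$. Then $g=\rho\,\mathrm du^+\mathrm du^-$. Each of $u^\pm$ is strictly monotone on the connected level sets of the other, so $(u^+,u^-)$ is an embedding. Each non-empty horizontal or vertical section of its image is an interval which meets the diagonal. This implies causal convexity. The embedding descends to the required chart.

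(ii) It suffices to consider the case where $\iota_1$ is as in (i). Then $\iota_2$ lifts to a map $(f^+(u^+),f^-(u^-))$ with $(f^\pm)'>0$. If $\Sigma$ is compact, then $\iota_2(\Sigma)$ is an embedded spacelike circle, and hence $f^\pm\in\mathcal G$. Otherwise we use that $\iota_2(\Sigma)$ is acausal in $Z$, by causal convexity. So $f^\pm$ is injective modulo $2\pi$, and its restriction to a compact subinterval of $(-1,1)$ extends to an element of $\mathcal G$.
\end{proof}

\subsection{The Fock space of the circle}

Let $\HR$ be the symmetric Fock space over $\ell^2(\Z)$, with vacuum $\Omega$, annihilators $a_k$ and number operator $N$. Put $\omega_k=\max(|k|,1)$, $H_0=\dG(\omega)$ and
$$\phi(x)=\sum_k\frac{a_ke^{ikx}+a_k^*e^{-ikx}}{\sqrt{4\pi\omega_k}},\qquad \Pi(x)=-i\sum_k\sqrt{\frac{\omega_k}{4\pi}}\,\big(a_ke^{ikx}-a_k^*e^{-ikx}\big).$$
The vacuum covariance of $\phi$ is
\begin{align}\label{Cov}
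 G(x-y)=\frac1{4\pi}-\frac1{2\pi}\log\Big|2\sin\frac{x-y}2\Big|.
\end{align}
Let $\F$ be the linear span of the occupation number basis. It is dense in the Fr\'echet spaces
$$\NN:=\bigcap_j\dom N^j,\qquad \SS:=\bigcap_j\dom H_0N^j.$$
For a polynomial $Q(x,z)=\sum_{k\leq2n}Q_k(x)z^k$ with smooth coefficients and for $\alpha,\beta\in C^\infty(S^1)$, set
$$V(Q):=\int\wick{Q(x,\phi(x))}\df x,\qquad T(\alpha,\beta):=\int\wick{\tfrac\alpha2(\Pi^2+\phi'^2)+\beta\,\Pi\phi'}\df x.$$
All powers of $G$ are integrable, so $V(Q)$ is a Wick polynomial with square summable kernels. It therefore maps $\NN$ continuously to itself, with bounds which only involve $\max_k\|Q_k\|_\infty$.

With the currents $j_\pm=(\Pi\pm\phi')/\sqrt2$, we have
$$T(\alpha,\beta)=\frac12\int\big((\alpha+\beta)\wick{j_+^2}+(\alpha-\beta)\wick{j_-^2}\big)\df x.$$
The current $j_+$ contains only modes $k\leq0$, and $j_-$ only modes $k\geq0$. Consequently,
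\begin{align}\label{Tsplit}
 T(\alpha,\beta)=\dG(\tm)+R,\qquad \tm=\omega^{1/2}\mathsf a\,\omega^{1/2},
\end{align}
where $R$ is a quadratic Wick polynomial with rapidly decreasing kernels. The operator $\mathsf a$ is block diagonal. Its blocks are the compression of $\alpha-\beta$ to the modes $k>0$, the compression of $\alpha+\beta$ to the modes $k<0$, and the mean value of $\alpha$ for $k=0$. Since $|\sqrt{kl}-l|\leq|k-l|$ for $k,l>0$, the operator $\tm-\mathsf a\omega$ is bounded. In particular, $T(\alpha,\beta)$ maps $\SS$ continuously to $\NN$.

We call $A=T(\alpha,\beta)+V(Q)$ a \emph{generator} if all coefficients are real, and a \emph{positive generator} if in addition $\alpha>|\beta|$ and $Q_{2n}>0$. Generators are symmetric on $\SS$. A family of generators is called smooth or compact if its family of coefficients is.

\begin{Prop}\label{Forms}
There is a constant $c_0\geq0$ such that $\Lambda:=H_0+V(z^{2n})+c_0$ satisfies $\Lambda\geq1+\frac12H_0$ on $\SS$. Every generator satisfies $\pm A\leq C\Lambda$, and every positive generator satisfies $A\geq c\Lambda-C$. The constants are uniform on compact families.
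\end{Prop}

The proof is given in Appendix A.

\subsection{Cauchy problems}

Let $A(s)$, $s\in\R$, be a smooth family of positive generators. The following theorem is proved in Appendix B.

\begin{Thm}\label{Cauchy}
For every $\chi\in C^\infty(\R,\NN)$ which vanishes for $s\leq s_0$, there is a unique $\psi\in C^\infty(\R,\SS)$ which vanishes for $s\leq s_0$ and solves
\begin{align}\label{Schr}
 (\partial_s+iA)\psi=\chi.
\end{align}
The map $\chi\mapsto\psi$ is continuous. If $A$ and $\chi$ depend smoothly on finitely many parameters, then so does $\psi$. The same holds with the direction of time reversed.
\end{Thm}

By a \emph{smooth solution} we mean a smooth $\SS$-valued solution of (\ref{Schr}) with $\chi=0$.

\begin{Cor}\label{Propagator}
A smooth solution on an open interval extends uniquely to $\R$, and the extension depends continuously on it. There is a unique strongly continuous family of unitaries with $U(s,s')\psi(s')=\psi(s)$ for all smooth solutions $\psi$. For $\chi\in C_c^\infty(\R,\NN)$, the curve
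\begin{align}\label{Garding}
 s\longmapsto\int U(s,s')\chi(s')\df s'
\end{align}
is a smooth solution, which depends continuously on $\chi$.
\end{Cor}

\begin{proof}
Scalar products of smooth solutions are constant, which gives uniqueness. To extend $\psi$ to the future, take a cut-off $\theta$ which rises from $0$ to $1$ inside the interval and solve (\ref{Schr}) with source $\psi\,\partial_s\theta$. The extension to the past is analogous.

Let $\psi_0\in\F$, and let $\theta$ rise from $0$ to $1$ on $[s_1-\e,s_1-\frac\e2]$. The forward solution $\psi$ with source $\psi_0\,\partial_s\theta$ is a smooth solution for $s>s_1-\frac\e2$. The difference $\psi-\theta\psi_0$ has the source $-i\theta A\psi_0$, so $\|\psi(s_1)-\psi_0\|\leq C\e$. Hence the values of smooth solutions at any time $s_1$ are dense in $\HR$, which gives $U$. Pairing with smooth solutions gives Duhamel's formula for all $C^1$-curves in $\SS$. Thus (\ref{Garding}) is the difference of the forward and the backward solution of (\ref{Schr}).
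\end{proof}

\section{Local Construction}

\subsection{Families of Cauchy surfaces}

A \emph{potential} is a polynomial $Q(p,z)=\sum_{k\leq2n}Q_k(p)z^k$ with real coefficients in $C^\infty(Z)$ and $Q_{2n}>0$. For a positive function $\gamma$, we define an operator on polynomials in $z$ by
\begin{align}\label{Wdef}
 \W_\gamma:=\gamma\exp\Big(\frac{\log\gamma}{8\pi}\,\partial_z^2\Big),\qquad\text{so that}\qquad\W_{\gamma_1}\W_{\gamma_2}=\W_{\gamma_1\gamma_2}.
\end{align}
Its meaning is the following. On a circle with metric $\gamma\,\mathrm dx^2$, let $\sigma$ be the squared distance and $\ell^2=e$. By (\ref{Cov}), the difference between $G$ and the Hadamard singularity $-\frac1{4\pi}\log(\sigma/\ell^2)$ equals $\frac1{4\pi}\log\gamma$ on the diagonal. Hence $\wick{\W_\gamma Q}$ is $\gamma$ times $Q(\phi)$, normal ordered with respect to the Hadamard singularity. The $P(\phi)_2$ model for the metric $\rho g_0$ thus corresponds to the potential $\W_\rho P$.

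We regard $e=(e^+,e^-)\in\mathcal G^2$ as the parametrized spacelike circle $u^\pm=e^\pm(x)$ in $Z$. For a smooth path $e_s$ in $\mathcal G^2$, define $y^\pm$, the lapse $\alpha$, the shift $\beta$ and the induced metric $\gamma$ by
$$\partial_se^\pm=y^\pm(e^\pm)',\qquad y^\pm=\beta\pm\alpha,\qquad\gamma=(e^+)'(e^-)'.$$
The generator of the potential $Q$ along the path is
\begin{align}\label{Generator}
 A^e_Q(s):=T(\alpha,\beta)+V\big(\alpha\,\W_\gamma(Q\circ e_s)\big).
\end{align}
It is positive if the path is \emph{timelike}, that is, if $\pm\partial_se^\pm>0$. In this case we denote the propagator by $U^e_Q$. For the \emph{standard path} $e_s^\pm(x)=x\pm s$ we write $U_Q$. A timelike path is called \emph{admissible} if it is standard for large $|s|$. The admissible paths form a convex set.

\begin{Lem}\label{Flat}
Let $e$ depend smoothly on $(r,s)$. Let $A$ and $\widetilde A$ be the generators (\ref{Generator}) in the directions $s$ and $r$, which need not be timelike. Then there is a smooth real function $\kappa(r,s)$, independent of $Q$, such that for all $\chi,\psi\in\SS$
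\begin{align}\label{Curvature}
 \br{\chi}{(\partial_rA-\partial_s\widetilde A)\psi}+i\br{\widetilde A\chi}{A\psi}-i\br{A\chi}{\widetilde A\psi}=\kappa\,\br\chi\psi.
\end{align}
\end{Lem}

\begin{proof}
Both sides are continuous on $\SS\times\SS$, so we may take $\chi,\psi\in\F$ and compute commutators as forms on $\F$ by Wick's theorem. In a commutator with $T$, the single contractions give the normal ordered Poisson bracket. The double contractions only involve the part $R$ in (\ref{Tsplit}) and converge absolutely.

A tilde marks the quantities belonging to the direction $r$. From $\partial_r\partial_se=\partial_s\partial_re$ we obtain, for both signs,
\begin{align}\label{yy}
 \partial_ry-\partial_s\widetilde y=\widetilde yy'-y\widetilde y'.
\end{align}
Write $T(y)$ for $T(\alpha,\beta)$. Since $i[T(y),j_\pm]=(y^\pm j_\pm)'$, we have $i[T(\widetilde y),T(y)]=T(y\widetilde y'-\widetilde yy')+\kappa$, where the real number $\kappa$ is the double contraction. By (\ref{yy}), the terms of (\ref{Curvature}) which do not contain $Q$ add up to $\kappa$.

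Next, $i[T(\alpha,\beta),\phi]=\alpha\Pi+\beta\phi'$. The double contraction of $T(\alpha,\beta)$ with two fields is therefore
$$\br{\Omega}{i[T(\alpha,\beta),\phi(x_1)\phi(x_2)]\Omega}=\big(\beta(x_1)-\beta(x_2)\big)\,G'(x_1-x_2).$$
This function is smooth and equals $-\beta'/2\pi$ on the diagonal. After an integration by parts, we get for any polynomial $B(x,z)$
\begin{align}\label{TV}
 i[T(\alpha,\beta),V(B)]=\int\alpha\,\wick{\partial_zB\;\Pi}\df x-V\big((\beta B)'\big)-\frac1{4\pi}V\big(\beta'\partial_z^2B\big).
\end{align}
Now put $B=\W_\gamma(Q\circ e)$. Modulo multiples of $\widetilde\alpha$, we have $\partial_r\log\gamma=2\widetilde\beta'+\widetilde\beta(\log\gamma)'$ and $\partial_r(Q\circ e)=\widetilde\beta(Q\circ e)'$. More precisely, (\ref{Wdef}) gives
$$\partial_rB=\widetilde\beta B'+2\widetilde\beta'B+\frac{\widetilde\beta'}{4\pi}\partial_z^2B+\widetilde\alpha\,Y,$$
where $Y$ depends on the circle $e$ and on $Q$, but not on the direction of differentiation. The third term cancels the last term of (\ref{TV}), and we find
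$$\partial_rV(\alpha B)+i[T(\widetilde y),V(\alpha B)]=V\big((\partial_r\alpha+\alpha\widetilde\beta'-\alpha'\widetilde\beta)B\big)+\int\alpha\widetilde\alpha\,\wick{Y+\partial_zB\;\Pi}\df x.$$
Subtract the same identity with the two directions exchanged. The last integral drops out. The remaining coefficient of $B$ vanishes, because (\ref{yy}) implies
$$\partial_r\alpha-\partial_s\widetilde\alpha=\widetilde\beta\alpha'+\widetilde\alpha\beta'-\beta\widetilde\alpha'-\alpha\widetilde\beta'.$$
Finally, $V(\alpha B)$ and $V(\widetilde\alpha B)$ commute.
\end{proof}

\begin{Thm}\label{Path}
For every admissible path $e$ there are $\vartheta\in\R$ and $L_0>0$ such that, for all potentials $Q$ and all $L\geq L_0$,
$$U_Q^e(L,-L)=e^{i\vartheta}\,U_Q(L,-L).$$
\end{Thm}

\begin{proof}
Join the standard path to $e$ by a straight line with parameter $r\in[0,1]$. For large $L_0$, we have $\widetilde A=0$ on a neighbourhood of $\{|s|\geq L_0\}$. Take two smooth solutions for the standard path. For every $r$, continue them from $s\leq-L_0$ to smooth solutions $\chi(r,s),\psi(r,s)$ along the $r$-th path. These are smooth in $(r,s)$ by Theorem \ref{Cauchy}. The Schr\"odinger equation and (\ref{Curvature}) give
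$$\partial_s\br{\chi}{(\partial_r+i\widetilde A)\psi}=-i\kappa\,\br\chi\psi.$$
The scalar product on the left vanishes at $s=-L$, and $\br\chi\psi$ is constant. For each $r$, the possible values of $\chi(r,L)$ are dense. Hence $\partial_r\psi(r,L)=-i\big(\int\kappa\df s\big)\psi(r,L)$, and we integrate over $r$.
\end{proof}

\subsection{Local $S$-matrices}

Let $Q$ be a potential, and let $F$ be a compactly supported polynomial such that $Q+F$ is a potential. For large $L$, the unitary
\begin{align}\label{Sdef}
 S_Q(F):=U_Q(0,-L)\,\Big[U_Q(L,-L)^{-1}U_{Q+F}(L,-L)\Big]\,U_Q(-L,0)
\end{align}
is independent of $L$. By Theorem \ref{Path}, the square bracket may be computed along any admissible path, since the phases cancel. A real, compactly supported polynomial of degree less than $2n$ is called a \emph{source}. A source may be added to every potential.

\begin{Prop}\label{Fact}
Let $\eta\in C^\infty(S^1)$ satisfy $|\eta'|<1$. Let $Q$, $Q+F_-$ and $Q+F_+$ be potentials with $\supp F_\pm\subset\{\pm(t-\eta(x))>0\}$. If $L$ is large, depending only on $\eta$, then the propagators from $-L$ to $L$ satisfy
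$$U_{Q+F_++F_-}=U_{Q+F_+}U_Q^{-1}U_{Q+F_-}.$$
\end{Prop}

\begin{proof}
Choose $\theta\in C_c^\infty(\R,[0,1])$ with $\theta(0)=1$ and $|\eta\,\partial_s\theta|<1$. The path $e_s^\pm=x\pm(s+\theta(s)\eta(x))$ is admissible. Its generator is independent of $F_+$ for $s\leq0$ and of $F_-$ for $s\geq0$. So the identity holds for the propagators along $e$, and Theorem \ref{Path} transfers it to the standard path.
\end{proof}

For a non-empty compact set $K\subset Z$, we have $J^-(K)=\{t\leq\eta_0(x)\}$ with a $1$-Lipschitz function $\eta_0$. A closed set disjoint from $J^-(K)$ is contained in $\{t>\eta_0(x)+\delta\}$ for some $\delta>0$. It is therefore separated from $K$ by a smooth function $\eta$ with $|\eta'|<1$. The same holds for $J^+(K)$. In particular, for sources $F_1,F_2,F_3$ with $\supp F_1\cap J^-(\supp F_3)=\emptyset$, we obtain the causal factorization
\begin{align}\label{Bogoliubov}
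 S_Q(F_1+F_2+F_3)=S_Q(F_1+F_2)\,S_Q(F_2)^{-1}S_Q(F_2+F_3).
\end{align}
Hence $S_Q(F_1)$ and $S_Q(F_3)$ commute if the supports are causally disjoint.

For $f\in\mathcal G^2$, define $f^*Q:=\W_{(f^+)'(f^-)'}(Q\circ f)$, and likewise $f^*F$. By (\ref{Wdef}), this operation sends the potential of a metric $\rho g_0$ to the potential of its pullback.

\begin{Prop}\label{Local}
Let $K\subset Z$ be compact.
\begin{itemize}
\item[(i)] If two potentials $Q_1,Q_2$ agree near $K^\diamond$, then there is a unitary $Y$ with $YS_{Q_1}(F)Y^{-1}=S_{Q_2}(F)$ for all sources $F$ supported in $K$.
\item[(ii)] If $f\in\mathcal G^2$, then there is a unitary $Y$ with $YS_Q(F)Y^{-1}=S_{f^*Q}(f^*F)$ for all such $F$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) The closed sets $J^\pm(K)\cap\supp(Q_2-Q_1)$ are disjoint. Choose $\theta\in C^\infty(Z,[0,1])$ equal to $1$ near the future one and to $0$ near the past one. Then $Q_3=Q_1+\theta(Q_2-Q_1)$ is a potential. The support of $Q_3-Q_1$ does not meet $J^-(K)$, and the support of $Q_2-Q_3$ does not meet $J^+(K)$. For large $L$, Proposition \ref{Fact} gives
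$$U_{Q_3}^{-1}U_{Q_3+F}=U_{Q_1}^{-1}U_{Q_1+F},\qquad U_{Q_2+F}U_{Q_2}^{-1}=U_{Q_3+F}U_{Q_3}^{-1}.$$
So we may take $Y=U_{Q_2}(0,L)\,U_{Q_3}(L,-L)\,U_{Q_1}(-L,0)$.

(ii) Along the path $f^\pm(x\pm s)$, the generator of $Q$ equals the generator of $f^*Q$ along the standard path. The functions $f^\pm-\mathrm{id}$ are bounded, and $(f^\pm)'\geq c$. For a slowly varying $\theta\in C_c^\infty(\R,[0,1])$, the path
$$e_s^\pm(x)=\theta(s)f^\pm(x\pm s)+(1-\theta(s))(x\pm s)$$
is therefore admissible. Take $\theta=1$ on an interval $[-L_1,L_1]$ during which the path sweeps over a neighbourhood of $K$, and compute the bracket in (\ref{Sdef}) along $e$. The result is the corresponding bracket for $f^*Q$, $f^*F$ and $L_1$, conjugated by $U_Q^e(-L_1,-L)$. This unitary does not depend on $F$.
\end{proof}

For real data $\zeta=(\zeta_0,\zeta_1)$ on $S^1$, let $W(\zeta)=\exp i\big(\phi(\zeta_1)-\Pi(\zeta_0)\big)$ be the Weyl operator. It shifts $(\phi,\Pi)$ by $(\zeta_0,\zeta_1)$ and depends strongly continuously on $\zeta\in H^{1/2}\oplus H^{-1/2}$.

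\begin{Lem}\label{Weyl}
For smooth $\zeta$, there are sources $F_\e$ supported in $[-\e,\e]\times\supp\zeta$ and phases $\lambda_\e$ such that $\lambda_\e S_Q(F_\e)\to W(\zeta)$ strongly as $\e\to0$.
\end{Lem}

\begin{proof}
Let $\theta$ rise from $0$ to $1$ inside $(-\e,\e)$. Put $w(t,x)=\theta(t)\big(\zeta_0(x)+t\zeta_1(x)\big)$, $F_\e=-z\,\partial_t^2w$ and $W_t=W(w,\partial_tw)$. The source $F_\e$ has the stated support. Along the standard path,
$$W_t^{-1}\big(\partial_t+iA_{Q+F_\e}\big)W_t=\partial_t+i\Big(T(1,0)+V\big(Q(\cdot,z+w)\big)-\phi(w'')+c_\e(t)\Big)$$
with a real function $c_\e$. Apart from $c_\e$, the coefficients on the right are bounded on $[-\e,\e]$, uniformly in $\e$. For $\psi_0\in\F$, Duhamel's formula applied to $e^{-i\int c_\e}W_t\psi_0$ gives
$$\lambda_\e U_{Q+F_\e}(\e,-\e)\psi_0=W(\zeta_0+\e\zeta_1,\zeta_1)\psi_0+\mathcal O(\e),$$
where $\lambda_\e$ is independent of $\psi_0$. Since $U_Q(\pm\e,0)\to1$ strongly, the claim follows.
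\end{proof}

\subsection{The local algebras}

Let $M\in\cat$, and let $K\subset M$ be compact. Choose a chart and a potential $Q$ on $Z$ which equals $\W_\rho P$ near $K^\diamond$. For sources $F$ on $M$ supported in $K$, put
$$S_M(F):=S_Q(\W_\rho F),$$
and let $\RR_M(K)$ be the von Neumann algebra generated by these unitaries. By Lemma \ref{Charts} (ii) and Proposition \ref{Local}, a different choice of chart and potential changes all $S_M(F)$ by conjugation with one unitary. Thus $\RR_M(K)$ is well defined up to a unique normal isomorphism which preserves the generators. For $K_1\subset K_2$ there is a normal inclusion $\RR_M(K_1)\subset\RR_M(K_2)$. We define $\A(M)$ as the $C^*$-inductive limit of the algebras $\RR_M(K)$.

\begin{Thm}\label{Functor}
The assignment $M\mapsto\A(M)$ extends to a causal, locally covariant quantum field theory which satisfies the time-slice axiom. For every morphism $j\colon M\to M'$ we have $\A(j)S_M(F)=S_{M'}(j_*F)$, and the unitaries $S_M$ satisfy (\ref{Bogoliubov}).
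\end{Thm}

\begin{proof}
The composition of $j$ with a chart of $M'$ is a chart of $M$, and $j(K^\diamond)=j(K)^\diamond$. Hence $\RR_M(K)\cong\RR_{M'}(j(K))$, with generators sent to generators. These isomorphisms define the injective homomorphism $\A(j)$, and their uniqueness implies functoriality. Causal relations in $M$ agree with those in $Z$, so (\ref{Bogoliubov}) and causality carry over to $M$.

Now suppose that $M\subset M'$ contains a Cauchy surface of $M'$. A smooth spacelike Cauchy surface $\Sigma$ of $M$, which exists by \cite{BS}, is then also one of $M'$. Use the chart of $M'$ from Lemma \ref{Charts} (i). Let $K\subset M'$ be compact. Then $I=\big(J_Z^+(K)\cup J_Z^-(K)\big)\cap\{t=0\}$ is a compact subset of $\Sigma$. Let $K_1\subset M$ be a compact neighbourhood of $I$, and choose $Q$ for the set $K\cup K_1$.

By Lemma \ref{Weyl} and (\ref{Bogoliubov}), the algebra $\RR_{M'}(K)$ commutes with $W(\zeta)$ for all smooth $\zeta$ supported in $S^1\setminus I$. Araki's duality theorem \cite{Ara} states that the commutant of the Weyl operators of a real subspace of the one-particle space is generated by the Weyl operators of its symplectic complement. Here the complement consists of the $\zeta\in H^{1/2}\oplus H^{-1/2}$ supported in $I$. These are limits of smooth data supported in the interior of $K_1$, whose Weyl operators belong to $\RR_{M'}(K_1)$ by Lemma \ref{Weyl}. Hence $\RR_{M'}(K)\subset\RR_{M'}(K_1)$, and $\A(M)\to\A(M')$ is onto.
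\end{proof}

\begin{Rmk}
For $M=Z$ and $Q=P$, the propagator is $e^{-isH}$, where $H$ is any self-adjoint extension of $T(1,0)+V(P)$. Up to the choice of Wick ordering, this is the usual $P(\phi)_2$ Hamiltonian in a periodic box.
\end{Rmk}

\section{Global Hadamard states}

For a potential $Q$, let $\D_Q\subset\HR$ be the dense subspace of values at $s=0$ of smooth solutions along the standard path. It carries the Fr\'echet topology of $C^\infty(\R,\SS)$. By Corollary \ref{Propagator}, each $S_Q(F)$ maps $\D_Q$ onto itself, because the two equations involved agree for large $|s|$. We first represent all of $\A(M)$ on one such domain and then show that its elements are Hadamard.

\subsection{Global construction of the fields}

If the Cauchy surfaces of $M$ are not compact, then $\W_\rho P$ need not extend to $Z$, and different compact sets require different potentials. Causal factorization allows us to make the choices compatible, so that no infinite volume estimate is needed.

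\begin{Prop}\label{Rep}
Fix a chart of $M$ and put $\D:=\D_P$. There is a faithful representation $\varrho$ of $\A(M)$ on $\HR$ with the following property. For every compact $K\subset M$, there are a potential $Q$, equal to $\W_\rho P$ near $K^\diamond$, and a unitary $Y$ with $Y\D_Q=\D$ such that
$$\varrho(X)=YXY^{-1},\qquad X\in\RR_M(K).$$
\end{Prop}

\begin{proof}
Choose Cauchy surfaces $\Sigma_\pm$ of $M$ and a partition of unity $\chi_++\chi_-=1$ on $M$ with $\supp\chi_\pm\subset J^\pm(\Sigma_\mp)$. Let $\theta_l\in C_c^\infty(M,[0,1])$ be equal to $1$ near any given compact set for all large $l$. Put
$$B_l^\pm:=\chi_\pm\theta_l\,(\W_\rho P-P).$$
By convexity, $P+B_m^+$ and $P+B_m^++B_l^-$ are potentials on $Z$. Write $\mathbf S=S_P$. For $F$ a source on $Z$ supported in $K$, consider
$$X_{l,m}(F):=\mathbf S(B_m^+)^{-1}\,\mathbf S(B_m^++B_l^-+F)\,\mathbf S(B_m^++B_l^-)^{-1}\,\mathbf S(B_m^+).$$

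The set $J^+(K)\cap J^-(\Sigma_+)$ is compact in $M$. So there is $l_0$ such that, for $l\geq l_0$, the support of $B_l^--B_{l_0}^-$ does not meet $J^+(K)$. By Proposition \ref{Fact}, the product of the two middle factors is independent of $l\geq l_0$, for every $m$.

Now fix $l=l_0$ and put $K_1=K\cup\supp B_{l_0}^-$. The set $J^-(K_1)\cap J^+(\Sigma_-)$ is compact in $M$. So there is $m_0$ such that, for $m\geq m_0$, the support of $B_m^+-B_{m_0}^+$ does not meet $J^-(K_1)$. By Proposition \ref{Fact}, the product of the first two factors and the product of the last two factors are independent of $m\geq m_0$.

Hence $X_{l,l}(F)$ is constant for large $l$, with a threshold which only depends on $K$. Put $Q=P+B_l^++B_l^-$. For large $l$, this potential equals $\W_\rho P$ near $K^\diamond$, and $X_{l,l}(F)=YS_Q(F)Y^{-1}$ with
$$Y=\mathbf S(B_l^+)^{-1}\,\mathbf S(B_l^++B_l^-)\,U_P(0,-L)\,U_Q(-L,0).$$
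This unitary maps $\D_Q$ onto $\D$. Thus $S_M(F)\mapsto\lim_lX_{l,l}(\W_\rho F)$ defines compatible, faithful and normal representations of all $\RR_M(K)$.
\end{proof}

By Theorem \ref{Cauchy}, $S_Q(r_1F_1)\cdots S_Q(r_mF_m)\Psi$ is a smooth $\D_Q$-valued function of $(r_1,\dots,r_m)$ for all sources $F_i$ and all $\Psi\in\D_Q$. We define
$$\Phi_Q(F)\Psi:=i\frac{\mathrm d}{\mathrm dr}\Big|_{r=0}S_Q(rF)\Psi.$$
Let $e$ be an admissible path. The \emph{orbit} of $\Psi\in\D_Q$ along $e$ is the smooth solution $\psi$ along $e$ which equals $U_Q(s,0)\Psi$ for large negative $s$. Differentiating (\ref{Sdef}) along $e$ shows that the orbit of $\Phi_Q(F)\Psi$ is given by (\ref{Garding}) with
\begin{align}\label{FieldSource}
 \chi(s)=V\big(\alpha\,\W_\gamma(F\circ e_s)\big)\,\psi(s).
\end{align}
Hence $\Phi_Q(F)\Psi\in\D_Q$ is bilinear and continuous in $F$ and $\Psi$, and $\Phi_Q(F)$ is symmetric. We extend it complex linearly in $F$.

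On $M$, we define the Wick powers for $0\leq k<2n$ and real $f\in C_c^\infty(M)$ by
\begin{align}\label{WickPowers}
 \phi^k(f)\Psi:=i\frac{\mathrm d}{\mathrm dr}\Big|_{r=0}\varrho\big(S_M(rfz^k)\big)\Psi,\qquad\Psi\in\D,
\end{align}
and we write $\phi=\phi^1$. On each compact set, $\phi^k(f)=Y\Phi_Q(f\,\W_\rho z^k)Y^{-1}$. The $m$-point functions of a vector in $\D$ are derivatives of expectation values of products of the $S_M(F)$. So they depend only on the induced state on $\A(M)$, and not on the chart.

\begin{Prop}\label{Fields}
The $\phi^k$ are hermitian operator valued distributions which leave $\D$ invariant and commute at spacelike separation. If $P'(z)=\sum_kp_kz^k$, then $\Box_g\phi=\sum_kp_k\phi^k$ on $\D$.
\end{Prop}

\begin{proof}
Commutativity follows by differentiating the commutation of the $S_M(F)$. It remains to check the field equation. Let $\chi,\psi$ be smooth solutions along the standard path. For the time zero operators $\phi(w),\Pi(w)$ with $w\in C^\infty(S^1)$, the canonical commutation relations give
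$$\partial_t\br\chi{\phi(w)\psi}=\br\chi{\Pi(w)\psi},\qquad\partial_t\br\chi{\Pi(w)\psi}=\br\chi{\big(\phi(w'')-V(w\,\partial_zQ)\big)\psi}.$$
Therefore $\Phi_Q(z\,\Box_{g_0}f)=\Phi_Q(f\,\partial_zQ)$. On the support of $f$, we have $\Box_{g_0}=\rho\,\Box_g$, $\W_\rho z=\rho z$ and $\partial_zQ=\W_\rho P'$.
\end{proof}

\subsection{Positivity of the energy}

It remains to estimate the wave front sets. We measure energy by the frequency of an orbit in time. Two facts are needed: an orbit has no large negative frequencies, and the evolution increases large frequencies by at most a fixed factor.

Let $A(s)$ be a smooth family of positive generators and $J$ a bounded open interval. We consider families which depend on $h\in(0,1]$ and possibly on further parameters, in which all estimates are uniform. A family in $C^\infty(\R,\NN)$ or $C^\infty(\R,\SS)$ is \emph{tempered} if each of its seminorms is bounded by some power of $h^{-1}$. Put $E:=ih\partial_s$. We say that a tempered family $\chi$ has \emph{energy in} a closed set $\Gamma\subset\R$ if
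$$\big\|1_{\{\operatorname{dist}(\cdot,\Gamma)>\e\}}(E)\,\theta\chi\big\|_{L^2(\R,\HR)}=\mathcal O(h^\infty)\qquad\text{for all }\theta\in C_c^\infty(J),\ \e>0.$$
Since $\|N^jw\|^2\leq\|w\|\,\|N^{2j}w\|$, the same estimate then holds with any power of $N$ inserted. Hence the property is preserved by applying $V(F_s)$, if the coefficients of $F_s$ and all their $s$-derivatives are uniformly bounded. Multiplication by $e^{-i\lambda s}$ shifts the energy by $h\lambda$.

\begin{Lem}\label{Energy}
There is a constant $C_J\geq1$ with the following property. Let $\delta>0$, let $\chi$ be tempered in $C^\infty(\R,\NN)$ with support in a fixed compact subset of $J$, and let $\psi$ be given by (\ref{Garding}).
\begin{itemize}
\item[(i)] If $\chi$ has energy in $[-\delta,\delta]$, then $\psi$ has energy in $[0,C_J\delta]$.
\item[(ii)] If $\chi$ has energy in $(-\infty,-\delta]$, then $\|\psi(s)\|=\mathcal O(h^\infty)$.
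\end{itemize}
\end{Lem}

\begin{proof}
We may make $A$ constant for large $|s|$ without changing it on $J$. We may also add a constant to $A$, since this shifts energies by $\mathcal O(h)$. By Proposition \ref{Forms}, we can thus assume
$$A\geq c\Lambda,\qquad\pm\partial_sA\leq\mu A,\qquad\pm\partial_s^lA\leq C_l\Lambda.$$
We use symbols $b(s,\tau)$ with compact support in $s$ for which $\partial_\tau b$ has compact support. Let $\Op(b)$ be the Weyl quantization in which $\tau$ corresponds to $E$. The usual semiclassical calculus \cite{Zw} applies to products with $A(s)$, which is a smooth function with values in the bounded forms for the norm defined by $\Lambda$. In particular, $[\Op(b),A]$ has the leading term $ih\Op(\partial_\tau b\;\partial_sA)$, and all terms of its expansion are supported in $\supp\partial_\tau b$. Scalar products are now taken in $L^2(\R,\HR)$, and solutions are tacitly cut off outside a large interval. Put
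$$\|w\|_h^2:=\|w\|^2+h\br w{\Lambda w}.$$

\emph{Step 1: elliptic estimates.} Let $u$ be a tempered solution of (\ref{Schr}), so that $(hA-E)u=-ih\chi$. Let $b_1=1$ near $\supp b$, and assume $\Op(b_1)\chi=\mathcal O(h^\infty)$. Put $w=\Op(b)u$ and $w_1=\Op(b_1)u$. Commuting $\Op(b)$ with $hA-E$ gives
\begin{align}\label{Elliptic}
 h\br w{Aw}=\br w{Ew}+\mathcal O(h)\|w_1\|_h^2+\mathcal O(h^\infty).
\end{align}
If $\supp b\subset\{\tau\leq-\e\}$, then $\br w{Ew}\leq-\frac\e2\|w\|^2+\mathcal O(h^\infty)$. It follows that $\|w\|_h^2\leq Ch\|w_1\|_h^2+\mathcal O(h^\infty)$. Iterating with slightly larger symbols, we get $w=\mathcal O(h^\infty)$. So every tempered family of smooth solutions has energy in $[0,\infty)$.

This proves (ii). Indeed, the constant $\|\psi(s)\|^2$ equals $\int\br{\psi(s')}{\chi(s')}_\HR\df s'$, which is $\mathcal O(h^\infty)$ by Plancherel's theorem.

If $b$ has compact support, then (\ref{Elliptic}) gives $\|w\|_h^2\leq C\|w\|^2+Ch\|w_1\|_h^2+\mathcal O(h^\infty)$. By iteration, we obtain the following. If $u=\mathcal O(h^r)$ in $L^2$ and $\chi=\mathcal O(h^\infty)$ microlocally on an open set, then $u=\mathcal O(h^r)$ in the norm $\|\cdot\|_h$ on compact subsets of this set.

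\emph{Step 2: propagation.} Let $\chi$ be as in (i), and let $u$ be the solution of (\ref{Schr}) which vanishes for $s\leq s_0:=\inf J$. Put $\sigma=\tau e^{-\mu(s-s_0)}$. We claim that for every $r$
\begin{align}\label{Induction}
 \Op(b)u=\mathcal O(h^r)\qquad\text{whenever }\supp b\subset\{\sigma\geq\delta'\}\text{ for some }\delta'>\delta.
\end{align}
For such symbols, $\Op(b)\chi=\mathcal O(h^\infty)$. The claim holds for some $r$ because $u$ is tempered. Assume it for a given $r$.

Choose $q=\theta(s)^2f(\sigma)^2$ as follows. The function $f$ vanishes for $\sigma\leq\delta'$, is positive for $\sigma>\delta'$ and equals $1$ for large $\sigma$, and the derivative of $f^2$ is the square of a smooth function. Then $\partial_\tau q=b^2$ for a real, compactly supported symbol $b$. The cut-off $\theta$ satisfies $\partial_s(\theta^2)=-\theta_1^2$ for $s\geq s_0-1$, where $\theta_1$ is smooth and positive on a prescribed compact subinterval of $[s_0,\infty)$. For $s\geq s_0-1$ we have
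$$\partial_sq=-\theta_1^2f^2-\mu\tau b^2.$$
Since $\partial_s+iA$ is skew-symmetric,
$$\br u{[\Op(q),\partial_s+iA]u}=2\re\br{\Op(q)u}\chi=\mathcal O(h^\infty).$$
We expand the commutator and put $w=\Op(b)u$. The lower order terms are estimated by (\ref{Induction}). Those containing $A$ are supported in the compact set $\supp b$, where Step 1 controls the norm $\|\cdot\|_h$. We obtain
$$\|\Op(\theta_1f)u\|^2+\br w{(\mu E-h\,\partial_sA)w}=\mathcal O(h^{2r+1}).$$
By (\ref{Elliptic}), the second term equals $h\br w{(\mu A-\partial_sA)w}+\mathcal O(h^{2r+1})$, and $\mu A-\partial_sA\geq0$. Hence $\Op(\theta_1f)u=\mathcal O(h^{r+1/2})$. As $\delta'>\delta$ and the subinterval are arbitrary, (\ref{Induction}) holds with $r+\frac12$.

So $u$ has energy in $(-\infty,C_J\delta]$ with $C_J=e^{\mu|J|}$. The same argument with reversed time applies to the backward solution. Their difference is $\psi$, which has energy in $[0,\infty)$ by Step 1. This proves (i).
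\end{proof}

\begin{Thm}\label{Hadamard}
Every $\Psi\in\D$ is Hadamard for the fields $\phi^k$, $0\leq k<2n$.
\end{Thm}

\begin{proof}
By the kernel theorem, a product of fields applied to $\Psi$ is an $\HR$-valued distribution on $M^m$. The assertion only concerns compact subsets of $M$. By Proposition \ref{Rep}, we may therefore work with $\Phi_Q$ and $\Psi\in\D_Q$.

Let $(p_1,\xi_1^0;\dots;p_m,\xi_m^0)$ be a point with $|\xi^0|=1$, $\xi_j^0\notin V^+$ and $\xi_i^0=0$ for $i>j$. There is a vector $X=\partial_t+v\partial_x$ with $|v|<1$ and $\xi_j^0(X)=-3c<0$. Let $F_i$ be sources supported in small coordinate neighbourhoods of the $p_i$, and let $J$ be a bounded open interval containing their time supports. Choose $\nu\in C_c^\infty(\R)$ with $|\partial_s\nu|<1$ and $\nu(s)=vs$ on $J$. The path $e_s^\pm=x+\nu(s)\pm s$ is admissible and has $\alpha=\gamma=1$.

Put $h=|\xi|^{-1}$. We let $\xi$ range over a conic neighbourhood of $\xi^0$ in which $h\xi_j(X)\leq-2c$ and $|h\xi_i(X)|\leq\delta$ for $i>j$. Define
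$$\Psi_{m+1}:=\Psi,\qquad\Psi_i:=\Phi_Q\big(e^{-i\xi_i\cdot p}F_i\big)\Psi_{i+1},$$
and let $\psi_i$ be the orbits along $e$. They are tempered by continuity of $\Phi_Q$. By (\ref{FieldSource}), the orbit $\psi_i$ is given by (\ref{Garding}) with
$$\chi_i(s)=e^{-i\xi_i(X)s}\;V\big(e^{-i\xi_i(\partial_x)x}\,F_i\circ e_s\big)\,\psi_{i+1}(s).$$
The coefficients inside $V$ and all their $s$-derivatives are bounded uniformly in $\xi$. So the energy of $\chi_i$ is that of $\psi_{i+1}$, shifted by $h\xi_i(X)$.

The orbit $\psi_{m+1}$ has energy in $\{0\}$. Repeated use of Lemma \ref{Energy} (i) shows that $\psi_{j+1}$ has energy in $[0,C\delta]$, with $C$ independent of $\delta$. Choose $\delta$ such that $C\delta\leq c$. Then $\chi_j$ has energy in $(-\infty,-c]$, and Lemma \ref{Energy} (ii) gives $\|\Psi_j\|=\mathcal O(h^\infty)$.

Finally, $\Psi_1=B\Psi_j$, where $B$ is the product of the remaining fields. Moving these to the other side of the scalar product, we get
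$$\|\Psi_1\|^2\leq\|\Psi_j\|\,\|B^*B\Psi_j\|=\mathcal O(h^\infty),$$
since the last factor is bounded by a power of $h^{-1}$. Thus the given point is not in the wave front set.
\end{proof}

Theorem \ref{Functor}, Propositions \ref{Rep} and \ref{Fields}, and Theorem \ref{Hadamard} together give the final result.

\begin{Thm}\label{Main}
Let $P$ be a real polynomial of degree $2n\geq4$ with positive leading coefficient. There is a causal, locally covariant quantum field theory $\A$ on $\cat$ which satisfies the time-slice axiom. Its local von Neumann algebras are generated by covariant unitaries $S_M(F)$ with the causal factorization property (\ref{Bogoliubov}).

For every $M\in\cat$, the algebra $\A(M)$ has a faithful, locally normal representation with a dense domain $\D$, invariant under all $S_M(F)$, such that:
\begin{itemize}
\item[(i)] The Wick powers (\ref{WickPowers}) are hermitian operator valued distributions which leave $\D$ invariant and commute at spacelike separation.
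\item[(ii)] The field equation $\Box_g\phi=P'(\phi)$ holds on $\D$, with the right hand side formed from these Wick powers.
\item[(iii)] Every vector in $\D$ is Hadamard in the sense of Definition \ref{DefHad}.
\end{itemize}
In particular, the $P(\phi)_2$ model has Hadamard states on every two-dimensional globally hyperbolic spacetime.
\end{Thm}

By (iii) and complex conjugation, every point in the wave front set of an $m$-point function has its last non-zero covector in $V^+$ and its first one in $-V^+$. For the two-point function this gives
$$\WF(\omega_2)\subset(-V^+\setminus0)\times(V^+\setminus0).$$
Together with (i), it follows that all $m$-point functions are smooth at mutually spacelike points. The theory is not free: at equal times, the commutator of $\Box_g\phi$ with $\partial_t\phi$ is $i\delta(x-y)$ times the normal ordered $P''(\phi)$, which is not a multiple of the identity. The proofs remain unchanged if the lower order coefficients of $P$ are smooth functions of the scalar curvature, which includes the usual non-minimal coupling.

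Two limitations should be noted. We have not proved the finer form of the condition in \cite{BFK}, in which the covectors at different points are related by parallel transport along the edges of a graph. Lemma \ref{Energy} controls the total energy of a singularity, but not its position. Moreover, the use of one Fock space and one form $\Lambda$ for all Cauchy surfaces is special to two dimensions.

\section*{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}
\renewcommand{\theDef}{\thesubsection.\arabic{Def}}
\setcounter{subsection}{0}\setcounter{equation}{0}\setcounter{Def}{0}

\subsection{Proof of Proposition \ref{Forms}}

We identify $\HR$ with $L^2$ of the Gaussian measure with covariance $G$, so that $V(Q)$ is a multiplication operator. The map $D\psi=(a_k\psi)_{k\in\Z}$ acts as a derivation. The $j$-fold commutator of $D$ with $V(Q)$ is multiplication by an $\ell^2(\Z^j)$-valued function $D^jV(Q)$, whose components are
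$$\int\wick{\partial_z^jQ(x,\phi(x))}\,\prod_{l=1}^j\frac{e^{-ik_lx}}{\sqrt{4\pi\omega_{k_l}}}\df x.$$
Its pointwise norm is denoted by $|D^jV(Q)|$. Let $\phi_0=(2\pi)^{-1/2}\int\phi\df x$ be the zero mode.

We use two standard facts \cite{Sim,Gro}. Polynomials $Y$ of degree at most $2n$ in the Gaussian variables satisfy $\|Y\|_{L^p}\leq p^n\|Y\|_{L^2}$ for $p\geq2$. By Minkowski's inequality, this extends to Hilbert space valued polynomials. Furthermore, the logarithmic Sobolev inequality implies
\begin{align}\label{LSI}
 N+Y\geq-\log\|e^{-Y}\|_{L^2}
\end{align}
on $\F$, for real $Y\in\bigcap_{p<\infty}L^p$.

\begin{Lem}\label{Nelson}
Let $Q,\widetilde Q$ be real with $Q_{2n}>0$, and let $\e,L>0$. Then, on $\F$ and uniformly on compact families of coefficients,
$$\e N+V(Q)-L\phi_0^2-L\sum_{j=1}^{2n}|D^jV(\widetilde Q)|\geq-C.$$
\end{Lem}

\begin{proof}
We follow Nelson's argument \cite[Chapter V]{Sim}. Let $Y$ be the sum of the last three terms. For $\kappa\geq3$, let $Y_\kappa$ be the same expression for the field $\phi_\kappa$ with modes $|k|\leq\kappa$. Its covariance $G_\kappa$ satisfies $G_\kappa(0)\leq C\log\kappa$, and it is bounded in each $L^p(S^1)$, $p<\infty$, by the Hausdorff--Young inequality. With $I_\kappa=\int\phi_\kappa^{2n}\df x$, we have
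$$V_\kappa(Q)\geq cI_\kappa-C(\log\kappa)^n,\qquad\phi_0^2\leq CI_\kappa^{1/n}.$$
For $j\geq1$, the function $B=\wick{\partial_z^j\widetilde Q(\cdot,\phi_\kappa)}$ is bounded by $C\big(|\phi_\kappa|^{2n-1}+(\log\kappa)^n\big)$. Young's inequality gives
$$|D^jV_\kappa(\widetilde Q)|^2=\iint B(x)\,G_\kappa(x-y)^jB(y)\df x\df y\leq\|G_\kappa^j\|_{L^n}\,\|B\|_{L^{2n/(2n-1)}}^2.$$
Hence $|D^jV_\kappa(\widetilde Q)|\leq C\big(I_\kappa^{1-1/2n}+(\log\kappa)^n\big)$, and altogether $Y_\kappa\geq-C(\log\kappa)^n$.

Since $\|G-G_\kappa\|_{L^2}\leq C\kappa^{-1/2}$, we have $\|V-V_\kappa\|_{L^2}\leq C\kappa^{-1/4}$ for $Q$ and $\widetilde Q$. The same bound holds for $D^j(V-V_\kappa)$, because the degree is bounded. Thus $\|Y-Y_\kappa\|_{L^p}\leq Cp^n\kappa^{-1/4}$. By Chebyshev's inequality with optimal $p$, the probability of $Y<-C(\log\kappa)^n-1$ is at most $C\exp(-c\kappa^{1/4n})$. So $e^{-Y/\e}\in L^2$, and (\ref{LSI}) applies to $Y/\e$.
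\end{proof}

\begin{proof}[Proof of Proposition \ref{Forms}]
By density, it suffices to work on $\F$. Lemma \ref{Nelson} with $Q=z^{2n}$ and $N\leq H_0$ gives $\Lambda\geq1+\frac12H_0$ for a suitable $c_0$, and also
\begin{align}\label{DV}
 |D^jV(\widetilde Q)|\leq C\Lambda,\qquad j\geq1.
\end{align}
Applied to $Cz^{2n}\mp Q$, it gives $\pm V(Q)\leq C\Lambda$. By (\ref{Tsplit}), we have $\pm T(\alpha,\beta)\leq C(H_0+1)$. This proves the upper bound.

Next we show that $T(\alpha,\beta)\geq-C$ if $\alpha>|\beta|$, by the usual argument for quantum energy inequalities \cite{Few}. Write $\alpha-\beta=w^2$ and $J_m=\int wj_-e^{-imx}\df x$. By Parseval's formula,
$$2\pi\int w^2\,\wick{j_-^2}\df x=\wick{J_0^2}+2\sum_{m>0}\wick{J_m^*J_m}\geq-2\sum_{m\geq0}\|J_m\Omega\|^2.$$
The last sum converges, because $J_m\Omega$ only involves Fourier coefficients of $w$ of index at least $m$. The current $j_+$ is treated in the same way with $m\leq0$.

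Now let $A$ be positive, and choose $c>0$ with $\alpha-2c>|\beta|$ and $Q_{2n}>c$. Since $T(1,0)=H_0-\frac12\wick{\phi_0^2}$, we get
$$A\geq cH_0+cV(z^{2n})+\big(cN+V(Q-cz^{2n})-c\phi_0^2\big)-C.$$
The bracket is bounded below by Lemma \ref{Nelson}.
\end{proof}

\setcounter{equation}{0}\setcounter{Def}{0}
\subsection{Proof of Theorem \ref{Cauchy}}

It suffices to work on a compact time interval. Adding a constant to $A$ only changes solutions by a phase, so we assume $A\geq c\Lambda$. Put $N_j:=(D^j)^*D^j=N(N-1)\cdots(N-j+1)$. For $\psi\in\F$, define
$$\|\psi\|_j^2:=\br{D^j\psi}{(\Lambda+\omega_{(1)}+\dots+\omega_{(j)})D^j\psi},$$
where $\omega_{(l)}$ acts on the $l$-th factor of $\ell^2(\Z)^{\otimes j}$. Since $N\leq2\Lambda$, we have $\|D^{j+1}\psi\|^2\leq2\|\psi\|_j^2$. So these norms control all powers of $N$.

\begin{Lem}\label{Commutator}
Let $\chi,\psi\in\F$. Every generator $B$ satisfies
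\begin{align}\label{Upper}
 |\br{N_j\chi}{B\psi}|\leq C\|\chi\|_j\sum_{l\leq j}\|\psi\|_l.
\end{align}
If $A=\dG(\tm)+R+V(Q)$ is a positive generator with $A\geq c\Lambda$, then
\begin{align}
 \re\br{N_j\psi}{A\psi}&\geq c\|\psi\|_j^2-C\sum_{l<j}\|\psi\|_l^2,\label{Lower}\\
 \re\br{H_0\psi}{\dG(\tm)\psi}&\geq c\|H_0\psi\|^2-C\br\psi{N\psi}.\label{Second}
\end{align}
The constants depend on $j$ and are uniform on compact families.
\end{Lem}

\begin{proof}
Write $B=\dG(\tm)+R+V$. We have $\br{N_j\chi}{B\psi}=\br{D^j\chi}{D^jB\psi}$, and the Leibniz rule gives
$$D^jB\psi=(B+\tm_{(1)}+\dots+\tm_{(j)})D^j\psi+\sum_{l=1}^j\binom jl\operatorname{Sym}\big((D^lV+D^lR)\otimes D^{j-l}\psi\big).$$
Here $D^lR$ denotes the iterated commutator, which is bounded relative to $(N+1)^{1/2}$. By the Cauchy--Schwarz inequality in the Gaussian space and (\ref{DV}),
$$\big|\br{D^j\chi}{D^lV\otimes D^{j-l}\psi}\big|\leq\big\||D^lV|^{1/2}D^j\chi\big\|\,\big\||D^lV|^{1/2}D^{j-l}\psi\big\|\leq C\|\chi\|_j\|\psi\|_{j-l}.$$
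The terms with $D^lR$ obey the same bound. The first term is estimated by Proposition \ref{Forms} and $\pm\tm\leq C\omega$, which gives (\ref{Upper}). For positive $A$ we have $\tm\geq c\omega$, which gives (\ref{Lower}).

On a subspace of fixed particle number, $H_0\,\dG(\tm)=\sum_{k,l}\omega_{(k)}\tm_{(l)}$. For $k\neq l$, the summand is at least $c\,\omega_{(k)}\omega_{(l)}$. For $k=l$, its real part is at least $c\,\omega_{(k)}^2-C$, since $\tm-\mathsf a\omega$ is bounded and $\mathsf a\geq c$. Summing gives (\ref{Second}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cauchy}]
Let $\mathsf p$ be the spectral projection of $H_0$ for $[0,K]$. Its range is a finite-dimensional subspace of $\F$, invariant under $H_0$ and $N$. Let $\psi$ be the solution in this subspace of $(\partial_s+i\mathsf pA)\psi=\mathsf p\chi$ which vanishes for $s\leq s_0$. The derivatives $\psi_m=\partial_s^m\psi$ satisfy
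\begin{align}\label{Galerkin}
 \mathsf p(A\psi_m+F_m)=i\psi_{m+1},\qquad F_m:=\sum_{l=1}^m\binom ml(\partial_s^lA)\psi_{m-l}+i\partial_s^m\chi.
\end{align}
We bound all $\psi_m$ in $\SS$ by seminorms of $\chi$, uniformly in $K$ and $s$, in three steps.

First, (\ref{Galerkin}) implies
$$\partial_s\Big(\br{\psi_m}{A\psi_m}+2\re\br{\psi_m}{F_m}\Big)=\br{\psi_m}{(\partial_sA)\psi_m}+2\re\br{\psi_m}{\partial_sF_m}.$$
The term $F_m$ involves only $\psi_0,\dots,\psi_{m-1}$, and $\partial_sF_m$ only $\psi_0,\dots,\psi_m$. Proposition \ref{Forms}, Gronwall's inequality and induction on $m$ therefore bound $\|\psi_m\|_0$ for all $m$.

Second, pair (\ref{Galerkin}) with $N_j\psi_m$ for $j\geq1$. We have
$$|\br{N_j\psi_m}{\psi_{m+1}}|\leq\|D^j\psi_m\|\,\|D^j\psi_{m+1}\|\leq\sqrt2\,\|\psi_m\|_j\|\psi_{m+1}\|_{j-1}.$$
With (\ref{Upper}) and (\ref{Lower}), this yields
$$\|\psi_m\|_j\leq C\Big(\|\psi_{m+1}\|_{j-1}+\sum_{l<j}\|\psi_m\|_l+\sum_{k<m}\sum_{l\leq j}\|\psi_k\|_l+\|D^j\partial_s^m\chi\|\Big).$$
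Induction on $j$, and for fixed $j$ on $m$, bounds all $\psi_m$ in $\NN$.

Third, assume that $\psi_0,\dots,\psi_{m-1}$ are bounded in $\SS$. Then $F_m$ is bounded in $\NN$. By (\ref{Galerkin}) and the second step, so is $\mathsf p\,\dG(\tm)\psi_m$. Applying (\ref{Second}) to $N^j\psi_m$ shows that $\psi_m$ is bounded in $\SS$.

Now let $K\to\infty$. A subsequence converges weakly, together with all time derivatives, in each of the Hilbert spaces which define $\SS$. The limit belongs to $C^\infty(\R,\SS)$ and obeys the same bounds. It solves (\ref{Schr}), as one sees by pairing with vectors in $\F$. Uniqueness follows from conservation of the norm.

All bounds are uniform on compact families of generators. Suppose that $A$ and $\chi$ depend smoothly on a parameter $r$. The difference $\psi_r-\psi_{r'}$ solves the equation for $A_r$ with the source $\chi_r-\chi_{r'}-i(A_r-A_{r'})\psi_{r'}$, which is $\mathcal O(|r-r'|)$ in $C^\infty(\R,\NN)$. Hence $\psi_r$ is continuous in $r$, and its difference quotients converge to the solution with source $\partial_r\chi-i(\partial_rA)\psi_r$. Iterating this argument proves smoothness. The estimates for reversed time are identical.
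\end{proof}

\end{document}
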